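\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\iC}{{\mathrm i}}
\newcommand{\E}{{\mathrm e}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\w}{\wedge}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title[Constant Levi curvature]
      {Convex hypersurfaces\\ of\\ constant Levi curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A real hypersurface in~$\bbC^{n+1}$ has Levi curvatures
$K_1,\ldots,K_n$, the normalized elementary symmetric functions of
the eigenvalues of its Levi form.

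It is proved that a compact convex hypersurface on which one of these
functions is constant is a round sphere. This is the analog for Levi
curvature of the theorems of Liebmann and S\"uss, and it settles the
convex case of the Alexandrov problem for Levi curvature, in every
dimension and with no symmetry hypothesis.

The equation is differentiated along non-unitary frames, of the kind
that occur in the geometry of hypersurfaces in unimodular complex
manifolds, and the radii of curvature are compared with a family of
Berger metrics.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

This article characterizes the round spheres, among the compact convex
hypersurfaces in~$\bbC^{n+1}$, by the constancy of a single Levi
curvature.

Let $M\subset\bbC^{n+1}$, $n\ge1$, be a smooth real hypersurface, and
let $\lambda_1,\ldots,\lambda_n$ be the eigenvalues of its Levi form
with respect to the Euclidean metric. The \emph{Levi curvatures}
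\cite{BG,ML} are
\[
K_j=\binom nj^{-1}\sigma_j(\lambda_1,\ldots,\lambda_n),\qquad 1\le j\le n.
\]
The \emph{Alexandrov problem} for Levi curvature asks whether a
compact embedded hypersurface with some $K_j$ constant must be a
sphere; see \cite{HL1,HL2,MM,MT}. Theorem~\ref{thm: main} below states:
\begin{quote}
\emph{If $M$ is the smooth boundary of a bounded convex domain
in~$\bbC^{n+1}$ and $K_j$ is constant for one value of~$j$, then $M$ is
a round sphere.}
\end{quote}
The problem for nonconvex hypersurfaces is not settled here.

For the ordinary mean curvatures, the convex case is the classical
theorem of Liebmann and S\"uss. Its standard proofs do not carry over.
Reflection in a real hyperplane does not preserve the Levi form,
Minkowski's integral formula fails for the Levi curvatures, and the
equation $K_j=1$ is nowhere elliptic.

Earlier results overcome these difficulties by means of symmetry or of
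a second curvature condition. Hounie and Lanconelli treated Reinhardt
domains in~$\bbC^2$~\cite{HL1} and a class of Reinhardt domains in
higher dimensions~\cite{HL2}. Martino and Tralli~\cite{MT} proved a
theorem of Jellett type in~$\bbC^2$ that applies to starshaped domains
with circular symmetry. Klingenberg~\cite{Kl} placed algebraic
conditions on the second fundamental form, and Monti and
Morbidelli~\cite{MoMo} classified the Levi umbilical examples. Martino
and Montanari~\cite{MM} treated starshaped domains whose ordinary mean
curvature is at most~$K_j^{1/j}$. As far as I know, the convex case has
been open even in~$\bbC^2$.

Section~\ref{sec: Levi} recalls an observation of Bryant~\cite{Br}: the
holomorphic volume form, with no help from a metric, normalizes the
determinant of the Levi form and so singles out a contact form. That
contact form has constant Euclidean length exactly when $K_n$ is
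constant. Consequently, $K_n$ can be measured in coframings that are
adapted to the volume form but are not unitary. On a strictly convex
hypersurface there is a minimum principle for the inverse of
the Levi form (Proposition~\ref{prop: min}), which can be phrased in such
coframings for~$K_n$ and serves
for all of the~$K_j$. The section ends with a proof that a compact
convex solution has positive principal curvatures.

In Section~\ref{sec: rigidity} the problem is carried to the unit
sphere $(S^{2n+1},g)$ by the Gauss map. The tensor~$W$ of radii of
curvature is compared with the Berger metrics
\[
\rho\,g-\gamma\,\theta^2,
\]
where $\theta$ is the unit contact form. At a point of contact, the
equation is differentiated twice along a frame that is sheared in the
direction of~$\theta$. A suitable choice of the shear and of~$\gamma$
finishes the proof when $n\le2$. For $n\ge3$, a comparison from below
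is needed as well.

The examination of an extreme principal curvature goes back to Hilbert.
The version used here is Hamilton's maximum principle for
tensors~\cite{Ha}, with the refinement due to Andrews~\cite{An} in
which the null vector is also varied. The proof of strict convexity is
modeled on the constant rank theorems for elliptic equations
(see~\cite{CGM}), with a theorem of Bony~\cite{Bo} making up for the
lack of ellipticity.

Section~\ref{sec: general} records some extensions and indicates where
convexity is needed.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Levi curvatures of convex hypersurfaces}\label{sec: Levi}

Let $M$ be a smooth immersed hypersurface in~$\bbC^{n+1}$, with unit
normal~$\nu$ and shape operator $h=\d\nu$. It will be called
\emph{convex} if $h\ge0$ and \emph{strictly convex} if $h>0$. The real
Euclidean inner product is denoted by $\la\ ,\ \ra$ and is used to
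identify symmetric operators with quadratic forms. All traces are real
traces, and $P^*$ is the adjoint of~$P$.

\subsection{Adapted coframings}

Put $T=J\nu$ and $\theta=\la T,\cdot\ra$. Let $D=\ker\theta$ be the
complex tangent space and $\pi:TM\to D$ the orthogonal projection. For
a real-linear map $P:D_x\to T_xM$, the complex-linear part of~$\pi P$ is
\[
P^+=\tfrac12(\pi P-J\pi PJ).
\]
Frequent use will be made of the fact that a conjugate-linear
endomorphism of~$D_x$ has trace zero.

\begin{definition}
Let $H=\pi h|_D$. The \emph{Levi operator} of~$M$ is the Hermitian
operator $L=H^+$, and $K_j=\sigma_j(\lambda)/\binom nj$, where
$\lambda_1,\ldots,\lambda_n$ are the eigenvalues of~$L$ over~$\bbC$.
\end{definition}

On the unit sphere, $L=1$. In general, $\nabla_UT=J\pi hU$, so that
$\d\theta(u,v)=2\la JLu,v\ra$ for $u,v\in D$. In particular, $D$ is
bracket generating wherever $L\ne0$.

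\begin{example}[Tubes]
The hypersurface $|\operatorname{Im}z|=\frac12$ is complete and convex,
and it also has $L=1$. Thus compactness cannot be omitted from the
theorem.
\end{example}

\subsubsection{Relation to the volume form}
Let $\Phi$ be the pullback to~$M$ of $\d z^0\w\cdots\w\d z^n$. Locally,
\begin{equation}\label{eq: Phi}
\Phi=\theta\w\eta_1\w\cdots\w\eta_n,
\end{equation}
where the $\eta_k$ annihilate~$T$ and form a unitary coframing of~$D$.
When $L>0$, Bryant~\cite[\S4.1]{Br} normalizes a factorization
$\Phi=\tilde\theta\w\tilde\eta_1\w\cdots\w\tilde\eta_n$ by the condition
$\d\tilde\theta=\iC\sum\tilde\eta_k\w\overline{\tilde\eta_k}$. Taking
determinants shows that
\[
\tilde\theta=K_n^{-1/(n+2)}\,\theta.
\]
His normalization uses the fact that \eqref{eq: Phi} is unchanged by
$\eta\mapsto G\eta+\xi\theta$, for any $G\in\mathrm{SL}(n,\bbC)$ and
$\xi\in\bbC^n$. A similar freedom appears in the following minimum
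principle.

\begin{proposition}[A minimum principle]\label{prop: min}
Suppose that $h>0$ at~$x$, and put $W=h^{-1}$. For every real-linear
$P:D_x\to T_xM$ and every Hermitian operator $b\ge0$ on~$D_x$,
\[
\tr\bigl(b\,P^*WP\bigr)\ge\tr\bigl(b\,(P^+)^*L^{-1}P^+\bigr).
\]
\end{proposition}

\begin{proof}
Let $G=L^{-1}P^+$. Since $b$ and $G$ are complex-linear,
\begin{align*}
0&\le\tr\bigl(b\,(P-hG)^*W(P-hG)\bigr)\\
&=\tr(b\,P^*WP)-2\tr(b\,G^*P^+)+\tr(b\,G^*LG).
\end{align*}
Each of the last two traces equals $\tr(b\,(P^+)^*L^{-1}P^+)$.
\end{proof}

\begin{remark}[The unimodular form of the principle]
Take $b=1$ and $\zeta_k=\eta_k\circ P^*$. The inequality of the
arithmetic and geometric means then gives
\[
K_n^{-1/n}=\min\Bigl\{\frac1{2n}\sum_k|\zeta_k|_W^2\ \Bigm|\
\Phi\w\bar\zeta_1\w\cdots\w\bar\zeta_n
=\Phi\w\bar\eta_1\w\cdots\w\bar\eta_n\Bigr\},
\]
the minimum being attained when $P$ is a multiple of $hL^{-1/2}$. The
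constraint does not involve the $\theta$- and $\bar\eta$-components of
the~$\zeta_k$. These components will be chosen to advantage in the proof
of Proposition~\ref{prop: above}.
\end{remark}

\subsubsection{Frames along a curve}
The connection $\pi\nabla$ on~$D$ is unitary, since it is the projection
of the flat connection of~$\bbC^{n+1}$ to a complex subbundle. Along a
curve in~$M$, let a prime denote the Levi-Civita derivative. For a
constant $\omega\in\bbR$, the equation $\pi v'=\omega Jv$ defines a
unitary transport of~$D$. Its solutions satisfy
\begin{equation}\label{eq: transport}
\begin{aligned}
v'&=\omega Jv-\la v,T'\ra T,\\
v''&=-\omega^2v-\la v,T'\ra T'
     -\bigl(\la v,T''\ra+2\omega\la Jv,T'\ra\bigr)T.
\end{aligned}
\end{equation}
This transport turns $H$ and $L$ into curves of operators on a fixed
space. Their derivatives will be denoted by dots. Note that
$\dot H^+=\dot L$.

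\subsection{The linearized equation}

Fix $j$ and put $f(L)=\frac{2n}j\log K_j(L)$. Define a Hermitian
operator $b=b(L)$ and a quadratic form~$q_L$ by
\[
f(L+E)=f(L)+\tr(bE)-\tfrac12q_L(E)+O(|E|^3).
\]
Then $b$ commutes with~$L$, and its eigenvalues are
$b_k=\frac nj\,\partial\log\sigma_j/\partial\lambda_k$. For example,
$b=L^{-1}$ when $j=n$.

\begin{proposition}[Properties of the linearization]\label{prop: b}
Suppose that $L\ge0$ and $K_j(L)>0$.
\begin{enumerate}
\item One has $b>0$ and $\sum b_k\lambda_k=n$. If
$\lambda_k\le\lambda_l$, then $b_k\ge b_l$ and
$b_k\lambda_k\le b_l\lambda_l$.
\item If $L>0$, then $1/\lambda_{\max}\le b\le1/\lambda_{\min}$ and
$0\le q_L(E)\le\tr(b\,EL^{-1}E)$.
\item If $L>0$ and $K_j=1$, then $\sum b_k\ge n$,
$\sum b_k\lambda_k^2\ge n$, and $\prod\lambda_k\le1$.
\end{enumerate}
\end{proposition}

\begin{proof}
At least $j$ of the $\lambda_k$ are positive, so $b>0$. Euler's identity
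gives $\sum b_k\lambda_k=n$. As a function of two of its variables,
$\sigma_j=c_0+c_1(\lambda_k+\lambda_l)+c_2\lambda_k\lambda_l$ with
$c_i\ge0$. This proves the rest of~(1).

By~(1), $b_k\lambda_k\le1$ at the least eigenvalue of~$L$ and
$b_k\lambda_k\ge1$ at the greatest, which gives the bounds on~$b$.
The function $\sigma_j^{1/j}$ is concave on positive Hermitian
operators~\cite{Ga}, so $f$ is concave and $q_L\ge0$. Next, consider
$L(\tau)=L^{1/2}\E^{\tau G}L^{1/2}$ with $G=L^{-1/2}EL^{-1/2}$. Its
first two derivatives at $\tau=0$ are $E$ and $EL^{-1}E$. Since
$\sigma_j$ is the trace on the $j$-th exterior power,
$\sigma_j(L(\tau))$ is a positive combination of real exponentials.
Hence $f(L(\tau))$ is convex, and this is the upper bound for~$q_L$.

Finally, let $f(L)=0=f(1)$. Concavity gives
$\sum b_k(1-\lambda_k)\ge0$. Convexity along $L^{1-\tau}$ gives
$\sum b_k\lambda_k\log\lambda_k\ge0$, and hence
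$\sum b_k\lambda_k(\lambda_k-1)\ge0$. The last assertion is Maclaurin's
inequality.
\end{proof}

When $K_j$ is constant on~$M$, two differentiations along a curve give
\begin{equation}\label{eq: Ldd}
\tr(b\ddot L)=q_L(\dot L).
\end{equation}
At a point under consideration, $v_1,\ldots,v_{2n}$ will always be the
image under~$b^{1/2}$ of a real orthonormal basis of~$D$. Thus
$\sum\la Pv_i,v_i\ra=\tr(bP)$ for every endomorphism~$P$ of~$D$. If the
$v_i$ are transported as in~\eqref{eq: transport}, then, at the initial
point,
\begin{equation}\label{eq: hvv}
\Bigl(\sum\la hv_i,v_i\ra\Bigr)''=\tr(b\ddot H)=\tr(b\ddot L)=q_L(\dot L).
\end{equation}

\subsection{Strict convexity}

\begin{proposition}[No flat directions]\label{prop: strict}
If $M$ is compact, connected and convex, and $K_j\equiv1$, then $h>0$.
\end{proposition}

\begin{proof}
First, there is an $\epsilon>0$ such that, everywhere on~$M$,
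\begin{equation}\label{eq: qeps}
q_L(E)\le2\tr\bigl(b\,E(L+\epsilon)^{-1}E\bigr).
\end{equation}
To see this, apply Proposition~\ref{prop: b}(2) to $L+\epsilon$. By
compactness, $q_{L+\epsilon}(E)=q_L(E)+O(\epsilon)|E|^2$ and
$b(L+\epsilon)\le(1+O(\epsilon))\,b(L)$, while the trace
in~\eqref{eq: qeps} is at least a fixed positive multiple of~$|E|^2$
for $\epsilon\le1$. The factor~$2$ therefore absorbs the errors.

Let $\kappa\ge0$ be the least eigenvalue of~$h$. The next claim is that
there is a constant~$c_0>0$ such that
\begin{equation}\label{eq: visc}
\sum\nabla^2\psi(v_i,v_i)\le c_0\bigl(\psi+|\pi\nabla\psi|\bigr)
\quad\text{at } x
\end{equation}
whenever $\psi$ is smooth, $\psi\le\kappa$ near~$x$, and
$\psi(x)=\kappa(x)$. Write $\approx$ for equality at~$x$ up to terms
bounded by a constant multiple of $\psi+|\pi\nabla\psi|$.

Choose a unit vector~$e$ at~$x$ with $he=\psi e$. The tensor $h-\psi$
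is nonnegative, so $(\nabla_Uh)(e,e)=\d\psi(U)$ for all~$U$. By the
Codazzi equation, $(\nabla_eh)e=\nabla\psi$. Along the geodesic with
velocity~$e$, it follows that $T'\approx0$ and
$T''\approx J\pi\nabla\psi\approx0$. Using \eqref{eq: transport} with
$\omega=0$ and then~\eqref{eq: hvv}, one finds
\[
\pi(\nabla_eh)|_D\approx\dot H,\qquad
\sum(\nabla^2_{e,e}h)(v_i,v_i)\approx q_L(\dot L).
\]
Moreover, the Gauss and Codazzi equations give
\[
(\nabla^2_{v,v}h)(e,e)-(\nabla^2_{e,e}h)(v,v)
=\la hv,v\ra|he|^2-|hv|^2\la he,e\ra\approx0.
\]
Put $V_i=-(L+\epsilon)^{-1}\dot Lv_i$. These vectors are bounded
independently of $x$ and~$\psi$. Along the geodesic with velocity~$v_i$
and parameter~$\tau$, extend $e$ and $V_i$ by parallel translation. The
function $(h-\psi)(e+\tau V_i,e+\tau V_i)$ has a minimum at $\tau=0$.
Hence, up to terms $\approx0$,
\begin{align*}
\sum\nabla^2\psi(v_i,v_i)
&\le\sum\bigl[(\nabla^2_{v_i,v_i}h)(e,e)+4(\nabla_eh)(v_i,V_i)
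      +2h(V_i,V_i)\bigr]\\
&\le q_L(\dot L)-2\tr\bigl(b\,\dot L(L+\epsilon)^{-1}\dot L\bigr)\le0.
\end{align*}
This proves~\eqref{eq: visc}.

Now let $x$ lie in the closed set $\Sigma=\{\kappa=0\}$. Let $\phi$ be
smooth near~$x$, with $\phi(x)=0$ and $\phi<0$ on
$\Sigma\setminus\{x\}$, and suppose that $\pi\nabla\phi(x)\ne0$. Since
$b>0$, for large~$p$ the function $\psi=\epsilon_1(\E^{p\phi}-1)$
strictly violates~\eqref{eq: visc} throughout a small closed ball
about~$x$, whatever the value of $\epsilon_1>0$. For small~$\epsilon_1$,
the function $\kappa-\psi$ is positive on the boundary of the ball. It
vanishes at~$x$, so it has an interior minimum $-\epsilon_2\le0$.
Applying \eqref{eq: visc} there to $\psi-\epsilon_2$ gives a
contradiction.

Thus every exterior normal to~$\Sigma$ is orthogonal to~$D$. Bony's
theorem~\cite[\S2]{Bo} states that a smooth vector field orthogonal to
all exterior normals of a closed set has a flow that preserves the set.
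Since $D$ is bracket generating, Chow's theorem shows that $\Sigma$ is
empty or all of~$M$. But $h$ is definite at a point of~$M$ farthest from
the origin.
\end{proof}

\section{Rigidity}\label{sec: rigidity}

In \S\S\ref{ssec: sphere}--\ref{ssec: below}, $M$ is compact, connected
and strictly convex, and $K_j\equiv1$.

\subsection{The equation on the sphere}\label{ssec: sphere}

The Gauss map is a covering of $S^{2n+1}$ and hence a diffeomorphism.
Since $T_xM=T_{\nu(x)}S^{2n+1}$ as subspaces of~$\bbC^{n+1}$, the
tensors $h$, $H$, $L$, $b$ and $W=h^{-1}$ can be regarded as tensors on
the sphere, and $T$, $\theta$ and $D$ become the standard ones. From
here on, $g$ and $\nabla$ are the metric and connection of the unit
sphere. In particular,
\begin{equation}\label{eq: T}
\nabla_UT=J\pi U,\qquad \nabla^2_{U,U}T=\theta(U)U-|U|^2T.
\end{equation}
Formulae \eqref{eq: transport}--\eqref{eq: hvv} hold equally along
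curves in the sphere.

If $\varphi$ is the support function of~$M$, then
$W=\nabla^2\varphi+\varphi g$. Thus $\nabla W$ is totally symmetric, and
the Ricci identity gives
\begin{equation}\label{eq: commute}
(\nabla^2_{e,e}W)(U,U)=(\nabla^2_{U,U}W)(e,e)+|e|^2W(U,U)-|U|^2W(e,e).
\end{equation}

\subsubsection{Notation at a point}
Fix a point and a unit tangent vector
\[
e=cT+sX,\qquad X\in D,\quad |X|=1,\quad c^2+s^2=1,
\]
and put $Y=JX$. (If $s=0$, any unit $X\in D$ will do.) Write
\begin{gather*}
U_i=hv_i=u_i+\ell_iT,\qquad u_i=Hv_i,\\
x_i=\la v_i,X\ra,\quad y_i=\la v_i,Y\ra,\quad
\hat x_i=\la u_i,X\ra,\quad\hat y_i=\la u_i,Y\ra.
\end{gather*}
Given tangent vectors~$V_i$, put $k_i=\theta(V_i)$. The index~$i$ will
be omitted in sums over $1\le i\le 2n$. For a symmetric tensor field~$B$,
set
\[
\cQ(B)=\sum\bigl[(\nabla^2_{U,U}B)(e,e)+4(\nabla_UB)(e,V)+2B(V,V)\bigr].
\]
Each summand is the second derivative of $B(e+\tau V,e+\tau V)$ along the
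geodesic with velocity~$U$. Consequently,
\begin{equation}\label{eq: Qpos}
\cQ(B)\ge0\quad\text{if $B\ge0$ everywhere and $B(e,e)=0$.}
\end{equation}

\begin{proposition}[Second variation along a frame]\label{prop: second}
Transport the $v_i$ by $\pi v'=\omega Jv$ along the geodesic with
velocity~$e$, and put $Z_i=V_i-(hv_i)'$. Then
\begin{multline}\label{eq: second}
2\sum W(Z,Z)-q_L(\dot L)
=\cQ(W)+\sum\Bigl[(1+2\omega^2)\la u,v\ra-4\omega\la V,Jv\ra\\
-W(e,e)|U|^2+4sky+2s(c+2\omega)\ell x+2s^2y\hat y\Bigr].
\end{multline}
Moreover, $\pi(hv_i)'=\dot Hv_i+\omega Ju_i+s\ell_iY$.
\end{proposition}

\begin{proof}
At the initial point, $T'=sY$ and $\pi T''=csX$ by~\eqref{eq: T}, so
\eqref{eq: transport} reads
\[
v'=\omega Jv-syT,\qquad v''=-\omega^2v-s^2yY-s(c+2\omega)xT.
\]
Extend each $U$ along the geodesic so that $U'=V$ initially, and
differentiate
\[
W(U-hv,U-hv)=W(U,U)-2\la U,v\ra+\la hv,v\ra
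\]
twice. The terms in~$U''$ cancel because $WU=v$ initially. What remains is
\begin{multline*}
2W(Z,Z)=(\nabla^2_{e,e}W)(U,U)+4(\nabla_eW)(U,V)+2W(V,V)\\
-4\la V,v'\ra-2\la U,v''\ra+\la hv,v\ra''.
\end{multline*}
Now sum over~$i$ and use \eqref{eq: hvv}, \eqref{eq: commute}, the
symmetry of~$\nabla W$, and $W(U,U)=\la u,v\ra$. The last assertion
follows by differentiating $hv=Hv+\theta(hv)T$.
\end{proof}

\subsubsection{Some algebraic estimates}
Suppose that $W\le\rho g$, and put
\[
N=\rho H-1\ge0,\qquad A=N^+=\rho L-1,\qquad S=N-A.
\]
Then $S$ is symmetric and conjugate-linear, and $A-S=-JNJ\ge0$. Let
$a_k=\rho\lambda_k-1\ge0$ be the eigenvalues of~$A$, and define
\begin{gather*}
m_1=\sum_{k=1}^nb_ka_k,\qquad m_2=\sum_{k=1}^nb_ka_k^2,\\
\beta=\la bY,Y\ra,\qquad\alpha=\la AY,bY\ra,\qquad\mu=\la SY,bY\ra.
\end{gather*}
Note that $0\le\alpha\le m_1$ and that
\begin{equation}\label{eq: XY}
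\sum x^2=\sum y^2=\beta,\qquad
\la NY,bY\ra=\alpha+\mu,\qquad\la NX,bX\ra=\alpha-\mu.
\end{equation}

\begin{proposition}[Pointwise inequalities]\label{prop: algebra}
With $t=\rho-1$,
\begin{gather}
m_1\le nt,\qquad m_1+m_2\ge n\rho t,\label{eq: m}\\
\tr(bN)=2m_1,\qquad\tr(bN^2)\ge2m_2+2\mu^2/\beta,\label{eq: traces}\\
|\mu|\le\alpha+\tfrac13m_2.\label{eq: mu}
\end{gather}
\end{proposition}

\begin{proof}
One has $m_1=n\rho-\sum b_k$ and
$m_1+m_2=\rho^2\sum b_k\lambda_k^2-n\rho$, so \eqref{eq: m} follows from
Proposition~\ref{prop: b}(3).

Next, $\tr(bN)=2m_1$ and $\tr(bN^2)=2m_2+\tr(SbS)$. The last trace is
at least $\la bSX,SX\ra+\la bSY,SY\ra$, and each of these two terms is
at least $\mu^2/\beta$ by the Cauchy--Schwarz inequality.

For~\eqref{eq: mu}, let $p_k$ be the squared moduli of the components
of~$Y$ in a unitary eigenbasis of~$L$, so that $\sum p_k=1$. Since
$\pm S\le A$,
\[
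\mu^2\le\la AY,Y\ra\la AbY,bY\ra
=\alpha^2+\sum_{k<l}p_kp_l\,a_ka_l(b_k-b_l)^2.
\]
If $a_k\le a_l$, then Proposition~\ref{prop: b}(1) gives
\[
0\le b_k-b_l\le b_l(\lambda_l/\lambda_k-1)\le b_l(a_l-a_k),
\]
and $a_ka_l(a_l-a_k)^2\le\frac4{27}a_l^4$. Since
$\sum_{k<l}p_kp_l\le\frac12$, it follows that
$\mu^2\le\alpha^2+\frac2{27}m_2^2\le(\alpha+\frac13m_2)^2$.
\end{proof}

\subsection{Comparison with a Berger metric}

\begin{proposition}[Contact from above]\label{prop: above}
Let $\rho$ and $\gamma\ge0$ be constants with
\[
\rho-2\gamma>1\qquad\text{and}\qquad
\delta:=\frac\gamma{\rho-\gamma}\le\frac18,
\]
and let $C=\rho g-\gamma\theta^2$. Suppose that $W\le C$ everywhere and
that $W(e,e)=C(e,e)$ for a unit vector~$e$. Then, at the base point
of~$e$,
\begin{equation}\label{eq: above}
m_1+\tfrac13m_2+\frac{\mu^2}\beta+4\delta\beta\le(2-8\delta)\,\mu.
\end{equation}
\end{proposition}

\begin{proof}
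Put $\rho_0=\rho-\gamma$, so that $\rho/\rho_0=1+\delta$ and
$W(e,e)=\rho s^2+\rho_0c^2$. Apply Proposition~\ref{prop: second} with
\begin{equation}\label{eq: choice}
\omega=\tfrac12c,\qquad V_i=\omega Ju_i+k_iT,\qquad
k_i=-s\,(y_i+\gamma\hat y_i)/\rho_0.
\end{equation}

\textsl{The left side of~\eqref{eq: second}.}
Let $P$ be the linear map with $Pv_i=Z_i$, and let $p=\pi hT$, so that
$\ell_i=\la p,v_i\ra$. Then $\pi Pv=-\dot Hv-s\la p,v\ra Y$. Hence
$P^+=-(\dot L+\Lambda)$, where
\[
\Lambda v=\tfrac12s\bigl(\la p,v\ra Y-\la p,Jv\ra JY\bigr).
\]
In particular, $P^+$ does not involve the shears~$k_i$. Write
$\|G\|^2=\tr(b\,G^*L^{-1}G)$. Propositions \ref{prop: min}
and~\ref{prop: b}(2) give
\[
2\sum W(Z,Z)-q_L(\dot L)\ge2\|\dot L+\Lambda\|^2-\|\dot L\|^2
\ge-2\|\Lambda\|^2.
\]
Since $\la L^{-1}Y,JY\ra=0$, $\sum\la p,Jv\ra^2=\sum\ell^2$, and
$L\ge1/\rho$,
\[
2\|\Lambda\|^2=s^2\la L^{-1}Y,Y\ra\sum\ell^2\le\rho s^2\sum\ell^2.
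\]

\textsl{The right side of~\eqref{eq: second}.}
By~\eqref{eq: Qpos}, $\cQ(W)\le\cQ(C)$. Along the geodesic with
velocity~$U$, the function $\la T,e+\tau V\ra$ has initial value~$c$.
By~\eqref{eq: T}, its first derivative is $k-s\hat y$ and its second
derivative is $s\ell\hat x-c|u|^2+2\omega|u|^2=s\ell\hat x$. Therefore
\[
\cQ(C)=\sum\bigl[\tfrac12\rho c^2|u|^2+2\rho k^2
-2\gamma(k-s\hat y)^2-2\gamma cs\,\ell\hat x\bigr].
\]

\textsl{Collecting terms.}
The two estimates yield
$0\le\sum(\mathrm{I}+\mathrm{II}+\mathrm{III})$, where
\begin{align*}
\mathrm{I}&=s^2\bigl(\la u,v\ra-\rho|u|^2\bigr)
 +\tfrac12c^2\bigl(\la u,v\ra-(\rho-2\gamma)|u|^2\bigr),\\
\mathrm{II}&=2\rho k^2-2\gamma(k-s\hat y)^2+4sky+2s^2y\hat y,\\
\mathrm{III}&=-\rho_0c^2\ell^2+2sc\,\ell\,(2x-\gamma\hat x).
\end{align*}
Put $\tilde x=\rho\hat x-x=\la Nv,X\ra$ and
$\tilde y=\rho\hat y-y=\la Nv,Y\ra$. The value of~$k$
in~\eqref{eq: choice} is the one that minimizes~$\mathrm{II}$, and it
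gives
\[
\rho\,\mathrm{II}=2s^2\bigl[y\tilde y-\delta(2y+\tilde y)^2\bigr]
\le2s^2\bigl[(1-4\delta)y\tilde y-4\delta y^2\bigr].
\]
Since $e$ lies in the kernel of $C-W$, one has
$sx=W(U,e)=C(U,e)=\rho s\hat x+\rho_0c\ell$. Thus
$\rho_0c\ell=-s\tilde x$, and
\[
\rho\,\mathrm{III}
=-s^2\bigl[(1-\delta)\tilde x^2+(4+2\delta)x\tilde x\bigr]
\le-2s^2(2+\delta)x\tilde x.
\]
As for~$\mathrm{I}$, note that
$\rho\sum(\la u,v\ra-\rho|u|^2)=-\tr\bigl(b(N+N^2)\bigr)$, that
$\sum\la u,v\ra=2n$, and that
$\sum|u|^2=\tr(bH^2)\ge\tr(bL^2)\ge2n$. Together with \eqref{eq: XY}
and~\eqref{eq: traces}, this gives
\[
\tfrac12\,n\rho\,(\rho-2\gamma-1)\,c^2\le s^2\mathcal E,
\]
where
\begin{align*}
\mathcal E&=-m_1-m_2-\frac{\mu^2}\beta-4\delta\beta
 +(1-4\delta)(\alpha+\mu)-(2+\delta)(\alpha-\mu)\\
&=-m_1-m_2-\frac{\mu^2}\beta-4\delta\beta
 +(2-8\delta)\mu+(1+5\delta)(\mu-\alpha).
\end{align*}
Because $\rho-2\gamma>1$, it follows that $s\ne0$ and $\mathcal E\ge0$.
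Finally, $(1+5\delta)(\mu-\alpha)\le\frac23m_2$ by~\eqref{eq: mu}, and
\eqref{eq: above} follows.
\end{proof}

\begin{remark}[Why a Berger metric is used]
A round comparison metric would give \eqref{eq: above} with $\delta=0$.
When $n=1$, that inequality is compatible with
Proposition~\ref{prop: algebra} however close $\rho$ is to~$1$. The
contradiction will come from the term $4\delta\beta$, which is gained by
shortening the Hopf circles.
\end{remark}

\subsection{Comparison with a round metric}\label{ssec: below}

\begin{proposition}[Contact from below]\label{prop: below}
Suppose that $rg\le W\le\rho g$ everywhere, for constants $r,\rho>0$,
and that $W(e,e)=r$ for a unit vector~$e$. Then, at the base point
of~$e$,
\[
n(1-r)\le2s^2|\mu|.
\]
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop: second} with $\omega=0$ and $V_i=(hv_i)'$.
The left side of~\eqref{eq: second} is $-q_L(\dot L)\le0$, while
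$\cQ(W)\ge\cQ(rg)\ge2r\sum k^2$ by~\eqref{eq: Qpos}. Now
$2rk^2+4sky\ge-2s^2y^2/r$, and $We=re$ implies $c\ell=s(x/r-\hat x)$.
Hence, by~\eqref{eq: XY},
\[
\sum\bigl(\la hv,v\ra-r|hv|^2\bigr)\le2s^2\sum(x\hat x-y\hat y)
=-4s^2\mu/\rho.
\]
Since $1/\rho\le h\le1/r$, one has $h-rh^2\ge(1-rh)/\rho$. The left side
is therefore at least $(\tr b-2nr)/\rho$, and $\tr b\ge2n$ by
Proposition~\ref{prop: b}(3).
\end{proof}

\subsection{Conclusions}

\begin{theorem}[The sphere theorem]\label{thm: main}
Let $M$ be a smooth, compact, connected, immersed hypersurface
in~$\bbC^{n+1}$, $n\ge1$, without boundary and with $h\ge0$. If $K_j$ is
constant for some $j\in\{1,\ldots,n\}$, then $M$ is a round sphere.
\end{theorem}

\begin{proof}
The constant is positive, because $h>0$ at a point farthest from the
origin. After a dilation, $K_j\equiv1$. By
Proposition~\ref{prop: strict}, $M$ is strictly convex.

For $\rho\ge1$, define
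\[
\delta=\min\Bigl(\frac{\rho-1}{2\rho},\,\frac18\Bigr),\qquad
\gamma=\frac{\rho\,\delta}{1+\delta},\qquad
C_\rho=\rho g-\gamma\theta^2.
\]
These metrics depend continuously on~$\rho$, with $C_1=g$ and
$C_\rho\ge\frac89\rho g$. Hence there is a least $\rho\ge1$ such that
$W\le C_\rho$ everywhere. Fix this~$\rho$.

If $\rho=1$, then $h\ge1$, so $L\ge1$, and $K_j=1$ forces $L=1$. The
nonnegative form $h-1$ then has trace zero on~$D$, so $hv=v$ for all
$v\in D$. Thus the map $z-\nu:M\to\bbC^{n+1}$, where $z$ is the position
vector, is annihilated by~$D$. Since $D$ is bracket generating, this map
is constant, and $M$ is a unit sphere.

It remains to exclude $t=\rho-1>0$. In that case $C_\rho-W$ has a null
vector at some point, which will be called the \emph{upper point}. Since
$2\gamma<2\rho\delta\le\rho-1$ and $\gamma/(\rho-\gamma)=\delta$,
Proposition~\ref{prop: above} applies there. By~\eqref{eq: mu},
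$\mu\le m_1+\frac13m_2$, so \eqref{eq: above} shows that
$\chi=\mu/\beta$ is positive and satisfies
\begin{equation}\label{eq: chi}
\chi^2+4\delta\le(1-8\delta)\chi.
\end{equation}
This requires $16\delta\le(1-8\delta)^2$, which is false for
$\frac1{28}\le\delta\le\frac18$. Consequently,
\begin{equation}\label{eq: small}
\delta=\frac t{2\rho}<\frac1{28},\qquad t<\frac1{13}.
\end{equation}

\textsl{The case $n\le2$.}
Work at the upper point. Since $\lambda_k\ge1/\rho$ and
$\prod\lambda_k\le1$, one has $\lambda_k\le\rho$. Thus $\beta\ge1/\rho$
by Proposition~\ref{prop: b}(2), and $a_k\le\rho^2-1\le3t$.
Using~\eqref{eq: m},
\[
\chi\le\rho\bigl(m_1+\tfrac13m_2\bigr)\le\rho^2m_1\le2t\rho^2
=4\delta\rho^3.
\]
But $\rho^{-3}=(1-2\delta)^3>1-8\delta$. Hence
$(1-8\delta)\chi<4\delta$, contrary to~\eqref{eq: chi}.

\textsl{The case $n\ge3$.}
Let $r$ be the minimum over the sphere of the least eigenvalue of~$W$,
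and call a point where it is attained the \emph{lower point}. Since
$\lambda_{\max}\ge1$, the number $t_*=1-r$ is nonnegative. Put
\[
R=\frac\rho r-1=\frac{t+t_*}r>0.
\]
Then $0\le N\le R$ everywhere, so $S=\frac12(N+JNJ)$ has norm at
most~$R/2$. Also $b\le\rho$ by Proposition~\ref{prop: b}(2). Thus, at
every point and for every choice of~$Y$,
\begin{equation}\label{eq: muR}
2|\mu|\le\rho R.
\end{equation}

At the lower point, let $e$ be a unit vector with $We=re$. Then
$\rho h-1\ge R\,e\otimes e$, so $N\ge Rs^2X\otimes X$.
By~\eqref{eq: traces},
\[
Rs^2\beta\le\tr(bN)=2m_1,\qquad
2\mu^2/\beta\le\tr(bN^2)\le2Rm_1.
\]
Multiplying these gives $s^2\mu^2\le2m_1^2\le2n^2t^2$.
Proposition~\ref{prop: below} now yields $t_*\le2\sqrt2\,t<\frac3{13}$,
so that $\rho/r<\frac75$ by~\eqref{eq: small}. Applying that proposition
again, this time with~\eqref{eq: muR}, one finds
\[
3t_*\le nt_*\le\rho R\le\tfrac32(t+t_*).
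\]
Hence $t_*\le t$, and so $r>\frac{12}{13}$ and $R\le2t/r$.

Return to the upper point. There $m_2\le Rm_1$, so \eqref{eq: m} gives
$m_1\ge n\rho t/(1+R)=nrt$. By \eqref{eq: above} and~\eqref{eq: muR},
\[
nrt\le m_1\le2\mu\le\rho R\le2\rho t/r.
\]
Therefore
$n\le2\rho/r^2<2\cdot\frac{14}{13}\cdot\frac{169}{144}<3$, a
contradiction.
\end{proof}

\begin{remark}[The unimodular normal flow]
In the language of~\cite{Br}, the case $j=n$ says that the spheres are
the only compact, convex, strictly pseudoconvex hypersurfaces
in~$\bbC^{n+1}$ whose canonical contact form has constant length.
Equivalently, they are the only ones on which the unimodular normal flow
has constant Euclidean normal speed.
\end{remark}

\section{Generalizations}\label{sec: general}

\subsection{Other functions of the Levi form}
For strictly convex~$M$, the proof uses the function $K_j$ only through
its homogeneity and Proposition~\ref{prop: b}. Let
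$F=\sum c_jK_j^{1/j}$, where $c_j\ge0$ and $\sum c_j=1$, and take
$f=2n\log F$. The resulting~$b$ is a positive combination of those
considered above. Moreover, $F$ is concave, it is log-convex along the
curves $L^{1/2}\E^{\tau G}L^{1/2}$, and $F\ge K_n^{1/n}$. Thus
Proposition~\ref{prop: b} holds for~$F$ when $L>0$, and a compact,
connected, strictly convex hypersurface with $F$ constant is a sphere.

\subsection{Lower regularity}
Citti, Lanconelli and Montanari~\cite{CLM} proved that a Lipschitz graph
in~$\bbC^2$ with smooth, nowhere-vanishing Levi curvature in the
viscosity sense is smooth. The boundary of a convex body is locally a
Lipschitz graph. Hence, for $n=1$, Theorem~\ref{thm: main} applies to
every convex body whose boundary satisfies $K_1=1$ in their viscosity
sense.

\subsection{Nonconvex hypersurfaces}
Convexity is used to make $W$ positive in Proposition~\ref{prop: min}
and to provide a first Berger metric above~$W$. The argument offers no
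substitute for either step when $h$ is indefinite. It leaves open the
Alexandrov problem for general embedded hypersurfaces, including
starshaped ones.

\end{document}
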